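\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newcommand{\A}{\mathbb A}\newcommand{\C}{\mathbb C}\newcommand{\F}{\mathbb F}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}\newcommand{\TT}{\mathbb T}
\newcommand{\cA}{\mathcal A}\newcommand{\cE}{\mathcal E}\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}\newcommand{\cL}{\mathcal L}\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}\newcommand{\cV}{\mathcal V}
\newcommand{\fP}{\mathfrak P}\newcommand{\fp}{\mathfrak p}\newcommand{\fo}{\mathfrak o}
\newcommand{\fm}{\mathfrak m}\newcommand{\bk}{\mathbf k}\newcommand{\one}{\mathbf 1}
\newcommand{\U}{\mathrm U}\newcommand{\GL}{\mathrm{GL}}\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Mat}{\mathrm M}\newcommand{\Gal}{\mathrm{Gal}}
\newcommand{\Sel}{\mathrm{Sel}}\newcommand{\Frob}{\mathrm{Frob}}
\newtheorem{theorem}{Theorem}[section]
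\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Non-vanishing mod $p$ of theta lifts for $(\U_n,\U_{n+1})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove, for every $n\ge2$, that a generic mod $p$ eigenform on a definite unitary group $\U_n$ has a theta lift to $\U_{n+1}$, and to larger unitary groups, which is non-zero mod $p$. We assume that the CM extension is unramified and that the prime $p$ is split and regular in a suitable sense. The proof uses no non-vanishing theorem for $L$-values or periods. We twist by tame characters of $p$-power order and show, by Ribet's method on $\U_{n+1,1}$, that the kernel of the equal rank lift is stable under multiplication by representation numbers. These separate Hermitian lattices, so the kernel is zero.
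\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
In characteristic zero, the Rallis inner product formula decides when a global theta lift vanishes (see \cite{GQT}). For a tempered form on $\U_n$, the lift to a unitary group in $n$ variables is obstructed by a central $L$-value, and from $n+1$ variables on only local obstructions remain. The formula does not decide the same question modulo a prime $p$, since a form which is non-zero mod $p$ can have Petersson norm divisible by $p$. In this article we prove non-vanishing mod $p$ from $n+1$ variables on, for all $n$.

\subsection{Non-vanishing modulo $p$ of theta lifts}
The problem, as formulated in \cite{Zh}, is the following.

\begin{question}
Does a $p$-primitive automorphic form have a $p$-primitive theta lift, for a suitable integral Bruhat--Schwartz function?
\end{question}

A positive answer is needed to turn the divisibility of an $L$-value by $p$ into a congruence between a theta lift and other forms, as in the program of Harris, Li and Skinner \cite{HLS}. For $(\U_n,\U_{n+1})$, rationality of the lift goes back to Harris \cite{Har}. Non-vanishing mod $p$ has been proved, under various hypotheses, for
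\begin{enumerate}
\item the lift from $\mathrm{GU}_2$ to $\mathrm{GU}_3$, by Finis \cite{Fin};
\item Yoshida lifts, by Hsieh and Namikawa \cite{HN};
\item Hida families of lifts from $\U_1$ to definite $\U_2$, by Lee \cite{Lee};
\item the pairs $(\mathrm O_{2n+1},\mathrm{Mp}_{4n})$, by Zhang \cite{Zh}.
\end{enumerate}
The first three concern groups of small rank. The last has arbitrary rank, but it lies one step outside the stable range, where the target has about twice the rank of the source. All four proofs end with periods over tori. For groups of large and nearly equal rank the relevant periods are taken over non-abelian groups, and we know of no earlier result.

Let $E/F$ be a CM extension, $n\ge2$, and $p$ a prime. Fix $\C\simeq\C_p$, with ring of integers $\cO$, maximal ideal $\fP$ and residue field $\kappa$. We assume throughout:
\begin{enumerate}[label=(C\arabic*)]
\item $E/F$ is unramified at all finite places and split above $2$.
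\item $p>n+3$, and $p$ splits completely in $E$.
\item $p$ does not divide the class number of $E$, and a unit of $E$ which is a $p$-th power in every completion above $p$ is a $p$-th power in $E$.
\end{enumerate}

Let $H$ be the unitary group of the standard definite space $V=E^n$, and $G_{r,s}$ that of the form $\mathrm{diag}(1_r,-1_s)$. Put $X=H(F)\backslash H(\A_f)$. Let $f\colon X\to\cO$ be locally constant and invariant under $H(\fo_v)$ at the inert places $v$. Its level at split places, including those above $p$, is arbitrary. So $\bar f=f\bmod\fP$ may come from a form of any algebraic weight. We consider the condition
\begin{enumerate}[label=(C\arabic*),start=4]
\item $\bar f$ is a non-zero Hecke eigenform at almost all split places, and it is \emph{generic}: for some $\sigma\in\Gal_E$, the eigenvalues $\alpha_i$ of $\sigma$ in the Galois representation of $\bar f$ satisfy $\alpha_i/\alpha_j\ne\chi(\sigma)$ for $i\ne j$, where $\chi$ is the cyclotomic character.
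\end{enumerate}
This holds, for example, if some element of $\Gal_{E(\mu_p)}$ has distinct eigenvalues. We assume neither irreducibility nor ordinarity.

In \S\ref{s:theta} we define a lattice of \emph{integral} Bruhat--Schwartz functions $\phi$. We divide the theta kernel $\theta_{r,s}(x,g;\phi)$ by a constant, so that its values at $x\in X$ and at the CM points $g$ lie in $\cO$ and not all in $\fP$. If a small compact open subgroup $K$ fixes $f$ and $\phi$, the theta lift is
\begin{equation}\label{e:lift}
\Theta_{\phi,f}(g)=\sum_{x\in X/K}f(x)\,\theta_{r,s}(x,g;\phi).
\end{equation}
Its values at CM points are integral, and we call it \emph{$p$-primitive} if one of them is a unit. For $s=0$ this is the usual notion on a definite group. For $s=1$ it means that the form has non-zero reduction on the Igusa tower (Lemma \ref{l:dense}).

\begin{theorem}\label{t:main}
Assume \textup{(C1)--(C4)}, and let $r\ge n$ and $r+s\ge n+1$. Let $m\ge1$ be such that the principal congruence subgroup $K(p^m)$ fixes $f$. Then there are an integral $\phi$ and a compact open subgroup $K=K(p^m)K^p$, fixing $f$ and $\phi$, such that the theta lift $\Theta_{\phi,f}$ to $G_{r,s}$ is $p$-primitive.

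One can take $\phi$ and $K$ unramified at all inert places, and $\phi_p$ equal to the characteristic function of $K(p^m)\times\Mat_{n,r+s-n}(\fo_p)$.
\end{theorem}

The main cases are the definite group $\U_{n+1}$ and the group $\U_{n,1}$.

\begin{remark}
(1) The bound $r+s\ge n+1$ is the natural limit, since for $r+s=n$ the lift vanishes whenever the central $L$-value does.

(2) Condition (C3) says that $E$ is $p$-rational with class number prime to $p$. For a fixed $E$ it is expected to hold for a set of primes of density one. Conditions (C1)--(C3) hold for $E=\Q(\sqrt{-3},\sqrt{-7})$, $p=37$ and $n\le33$: the class number is $1$, and $u=(5+\sqrt{21})/2$ has $u^{18}-1$ divisible by $37$ exactly once.

(3) We do not treat orthogonal groups, or ramification at non-split places. The function $\phi$ is ramified at auxiliary split places, which we do not bound.
\end{remark}

\subsection{Tame twists of the equal rank lift}
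The kernel $\theta_{n+1,0}$ restricts to $\theta_{n,0}\theta_{1,0}$. So we must show that the equal rank lift does not kill all the products $f\theta_{1,0}$. The equal rank lift can have a kernel. The main step is to show that the kernel disappears after a generic twist.

\begin{theorem}\label{t:intro}
Assume \textup{(C1)--(C3)}. Let $f'$ be a non-zero mod $p$ form on $H$ which has a cuspidal type $\tau$ at one split place \textup{(\S\ref{ss:H})}. Then there is a constant $c$ with the following property. For infinitely many $j$ there is a ring class character $\Psi_j$ of conductor prime to $p$, whose values are powers of $1+t$ in $\cO[t]/\Phi_{p^j}(1+t)$, such that the lift of $f'\otimes\Psi_j$ to $G_{n,0}$ is non-zero modulo $(\fP,t^c)$.
\end{theorem}

Here $\Phi_{p^j}$ is the cyclotomic polynomial, so the theorem is the vanishing of a tame $\mu$-invariant. Theorem \ref{t:twist} is the precise form. Theorem \ref{t:main} follows from it by a local computation with Whittaker functions.

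Call $f'$ \emph{null} if its twisted lifts tend to zero $t$-adically. We show that a null form is zero in three steps.
\begin{enumerate}[label=(\alph*)]
\item The constant terms of the lift to $\U_{n+1,1}$ are equal rank lifts. So if $f'$ is null, its lift to $\U_{n+1,1}$ is cuspidal mod $p$. If it were non-zero, Ribet's method would give Selmer classes, and we choose the $\Psi_j$ so that these cannot exist. Hence this lift vanishes too.
\item We restrict to $\U_n\times\U_{1,1}$ and expand in the second variable. It follows that $f'\cdot R$ is null, where $R(x)$ counts the vectors of given length, with congruence conditions, in the lattice $x$.
\item The functions $R$ separate lattices. So the restriction of $f'$ to a small open set is null. The lift of such a restriction is a single value of the theta kernel, which can be made non-zero unless $f'=0$.
\end{enumerate}

The method of (a) is that of Ribet \cite{Rib}, in the form given by Bella\"iche and Chenevier \cite{BC}. The closest precedent is OpenAI's work on the Selmer converse \cite{OA}, as explained by Burungale and Tian \cite{BT}. It uses the lift from definite $\U_2$ to $\U_{3,1}$, limits of tame ring class characters, and a choice of Frobenius elements that prevents Selmer classes from deforming. It works in characteristic zero, and it bounds a Fourier--Jacobi coefficient by a non-vanishing theorem for Hecke $L$-values. We use none of its results. In the usual congruence argument, non-vanishing of the lift is an input. Here the argument is run in the opposite direction, and (b) and (c) turn non-vanishing into the output. We also avoid a parity conjecture, by making a cyclotomic height non-zero.

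Some other ideas are borrowed. Tame twists of $p$-power order are studied by Kriz and Nordentoft \cite{KN}, and ultrafilter limits of Selmer groups by Sweeting \cite{Sw}. The use of Zariski density of CM points follows Hida \cite{Hi3}. The multiplicative structure in (b) appears in Nebe and Venkov \cite{NV}. Our Bruhat--Schwartz functions at $p$ are close to those of Liu \cite{Liu}.

\subsection*{Outline}
Sections \ref{s:forms} and \ref{s:theta} set up automorphic forms, theta lifts and their integral structures. In \S\ref{s:BS} we choose the Bruhat--Schwartz functions and state Theorem \ref{t:twist}. In \S\ref{s:main} we deduce Theorem \ref{t:main} from it. Section \ref{s:heart} proves Theorem \ref{t:twist}. The choice of characters is a problem in Galois cohomology and is made in Appendix \ref{app}.

\subsection*{Notations}
\begin{enumerate}
\item $\A$ is the ring of ad\`eles of $F$. A finite place $v$ of $F$ has ring of integers $\fo_v$, uniformizer $\varpi$ and residue field $k_v$ of order $q_v$. We put $\fo_p=\fo_F\otimes\Z_p$ and $F_\ell=F\otimes\Q_\ell$.
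\item ``Split'' and ``inert'' refer to $E/F$. At split places we identify unitary groups with general linear groups. $K(\mathfrak a)$ is the principal congruence subgroup of level $\mathfrak a$ in $H$.
\item $|\cdot|$ on $\C\simeq\C_p$ is the $p$-adic absolute value, and $\one_Y$ is the characteristic function of $Y$.
\item $\Gal_E$ is the absolute Galois group, $c$ is complex conjugation, and $M(1)=M\otimes\chi$.
\end{enumerate}

\section{Automorphic forms}\label{s:forms}
\subsection{The groups $H$ and $G$}
By (C1) we can choose $\delta\in E^\times$ with $\delta^c=-\delta$ such that $\delta\mathfrak d_F$ is supported on split places prime to $p$, where $\mathfrak d_F$ is the different. We choose a Hecke character $\mu$ of $E$ which restricts to the quadratic character of $E/F$. Its components at infinity are $(z/\sqrt{z\bar z})^{\pm1}$, with signs fixed in \S\ref{s:theta}. We may take $\mu$ ramified only above one split place $v\nmid p$ with $q_v\not\equiv1\bmod p$.

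Let $T\subset C=\U_r\times\U_s\subset G=G_{r,s}$, where $T$ is the diagonal torus. The point of the symmetric domain fixed by $C$ is a CM point, and it is ordinary by (C2). The complex structure is the one that makes the theta series of \S\ref{s:theta} holomorphic. For $\fp\mid p$ we identify $G(F_\fp)$ with $\GL_{r+s}(\Q_p)$ using the place of $E$ at which the first $r$ basis vectors span the connected part of the $p$-divisible group of this point. By \emph{CM points} we mean the elements of
\[
\cG=G(\A_f^p)\times C(\fo_p).
\]

\subsection{Automorphic forms on $H$}\label{ss:H}
For a ring $B$, let $\cA(B)$ be the module of locally constant functions $X\to B$ invariant under $H(\fo_v)$ for all inert $v$. We use the following consequences of base change \cite{Lab} and of the construction of Galois representations \cite{CH,Car}.

An irreducible $\pi$ occurring in $\cA(\C)$ has an $n$-dimensional representation $r_\pi$ of $\Gal_E$ with $r_\pi^c\simeq r_\pi^\vee(1-n)$. It is unramified at inert places, and compatible up to semisimplification with the local Langlands correspondence at split places prime to $p$. If $\pi$ is generic at one split place, then its base change is an isobaric sum of cuspidal representations, so $\pi$ is generic at all split places. Every eigensystem $\fm$ in $\cA(\kappa)$ lifts to characteristic zero, and so has a semisimple representation $\bar r_\fm$.

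Let $v_1\nmid p$ be a split place. Let $\nu$ be a character of the multiplicative group of the degree $n$ extension of $k_{v_1}$, of prime order different from $p$, with $n$ distinct conjugates. Let $\tau$ be an $\cO$-lattice in the corresponding cuspidal representation of $\GL_n(k_{v_1})$. A form in $\cA(\kappa)$ has \emph{type $\tau$} if it lies in the sum of the images of the $H(\fo_{v_1})$-maps $\tau\to\cA(\kappa)$. Let $\sigma_0\in\Gal_E$ be an inertia element above $v_1$ which generates tame inertia.

\begin{lemma}\label{l:type}
If $\fm$ occurs in the forms of type $\tau$, then $\bar r_\fm$ is absolutely irreducible, and $\sigma_0$ has no eigenvalue $1$ on $\bar r_\fm$ or $\bar r_\fm^c$.
\end{lemma}
\begin{proof}
The forms of level $K(v_1)$ and small level elsewhere are free over the group ring of $\GL_n(k_{v_1})$. So maps from $\tau$ lift to $\cO$, and $\fm$ lifts to a $\pi$ containing $\tau$. Then $\pi_{v_1}$ is supercuspidal of depth zero, and inertia acts on $r_\pi$ by the $n$ conjugates of $\nu^{\pm1}$. These remain distinct and non-trivial mod $\fP$, and Frobenius permutes them transitively.
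\end{proof}

\subsection{Automorphic forms on $G_{r,1}$}
Let $G=G_{r,1}$, with basis $e_1,\dots,e_{r+1}$. A weight $\bk$ is a tuple $(k_1\ge\dots\ge k_r;k_{r+1})$ at each real place. It is \emph{scalar} if $k_1=\dots=k_r$, and then $k_r-k_{r+1}$ is the classical weight. Let $P$ be the stabilizer of the line through $e_r+e_{r+1}$, and write $\cF_P$ for the constant term of a form $\cF$. Choose $\gamma_p\in\mathrm{SU}_{1,1}(\fo_p)$ taking $e_r,e_{r+1}$ to multiples of $e_r+e_{r+1}$, $e_r-e_{r+1}$ at each $\fp$. For scalar $\bk$, we also write $\bk$ for the continuous character of $T(F_p)$ such that forms of weight $\bk$ satisfy
\begin{equation}\label{e:weight}
\bk(z)\,\cF(z_fg)=\cF(g)\qquad(z\in T(F),\ g\in G(\A_f)).
\end{equation}

The Shimura variety of $G$ is a union of components of a PEL Shimura variety. Let $\mathrm{Ig}$ be the Igusa tower over the ordinary locus of a smooth toroidal compactification. Its Galois group is $C(\fo_p)$. Let $\cV$ be the space of functions on its special fibre over $\kappa$, and $\cV^0$ the subspace vanishing on the boundary. We only use $r\le n+1$. By (C2) all automorphism groups then have order prime to $p$, so levels need not be neat. We recall three standard facts.

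\smallskip\noindent
\textbf{(I1)} (\cite[\S\S2--3]{Hs}, \cite{Lan}.) Let $\cF$ be holomorphic of scalar weight, and invariant under the elements of $G(\fo_p)$ congruent to $\left(\begin{smallmatrix}1_r&*\\0&1\end{smallmatrix}\right)$ modulo a power of $p$. Then $\cF$ defines a bounded function on the generic fibre of $\mathrm{Ig}$, with supremum norm $\|\cF\|$. If $\|\cF\|\le1$, it has a reduction in $\cV$. Each $g\in\cG$ is a point of $\mathrm{Ig}$. After scaling by a period depending only on $\bk$, the value at this point is $\cF(g)$ up to a unit. The boundary values are $c_\bk\cF_P(\gamma_pg)$, $g\in\cG$, up to units, for a constant $c_\bk\neq0$. For $r=1$, the $q$-expansion coefficients at these cusps are likewise $c_\bk a_\beta(\cF,\gamma_pg)$, where the $a_\beta$ are the classical Fourier coefficients. The units do not depend on $\cF$.

\smallskip\noindent
\textbf{(I2)} (Hida's density theorem; \cite{Hi1}, \cite[Ch.~8]{Hi2}, \cite[\S4]{Hs}.) Let $r=n+1$. For $\fp\mid p$ put $t_1=\mathrm{diag}(1_{n+1},p^{-1})$ and $t_2=\mathrm{diag}(1_n,p^{-1},p^{-1})$. Let $N^+\subset G(\fo_\fp)$ be the upper unipotent radical of type $(n,1,1)$, and put $[t_i]=\sum ut_i$, summed over $u\in N^+/t_iN^+t_i^{-1}$. The normalized operators $U_{\fp,i}$, which in scalar weight are
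\[
U_{\fp,1}=p^{-n-1}\bk(t_1)[t_1],\qquad U_{\fp,2}=p^{-n}\bk(t_2)[t_2],
\]
preserve integrality and act on the $(N^+\cap C)$-invariants of $\cV$. They commute with $\GL_n(\fo_p)$. Let $N_C\subset C(\fo_p)$ be the upper unipotent subgroup. Any finite-dimensional subspace of $(\cV^0)^{N_C}$ lies in the reduction of the integral elements of a finite sum of spaces of classical cusp forms. These have the same tame level, they generate representations unramified at $p$, and their weights can be taken as regular as we wish.

\smallskip\noindent
\textbf{(I3)} (\cite{Lab,CH,Car}.) Let $\Pi$ be such a cuspidal representation, of very regular weight. It has a semisimple, pure, conjugate self-dual (up to twist) Galois representation $r_\Pi$ of dimension $n+2$. This is crystalline at $p$, unramified at inert places where $\Pi$ is, and compatible with the local Langlands correspondence at split places. Suppose that the $U_{\fp,i}$ have unit eigenvalues on a vector of $\Pi$. By weak admissibility, for $w\mid p$ the representation $r_\Pi|_{\Gal_{E_w}}$ then has an $n$-dimensional piece and a $2$-dimensional piece. The former is a subrepresentation if $w\in\Sigma$ and a quotient if $w\in\Sigma^c$. Here $\Sigma$ is a half of the places above $p$, independent of $\Pi$. The latter has a subcharacter $\xi_1$ with quotient $\xi_2$, and
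\begin{equation}\label{e:ratio}
\xi_1/\xi_2=\chi^{k_{n+1}-k_{n+2}-(n+1)}\quad\text{on inertia.}
\end{equation}
Up to fixed characters, $\xi_1$ and $\xi_2$ are given by the eigenvalues of the $U_{\fp,i}$ and of the last two coordinates of $T(\fo_p)$.

\begin{lemma}\label{l:dense}
Let $\cF$ be as in \textup{(I1)}.
\begin{enumerate}
\item If $r=1$ and $\ell\ne p$ is a prime, then
\[
\max_{g\in\mathrm{SU}_{1,1}(F_\ell)\times T(\fo_p)}|\cF(g)|=|c_\bk|\max_{\beta,\ z\in T(\fo_p)}|a_\beta(\cF,\gamma_pz)|.
\]
\item For any $r$, we have $\|\cF\|=\max_{g\in\cG}|\cF(g)|$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $x_0$ be the reduction of the base CM point.

(1) The component through $x_0$ is a Hilbert modular variety. By a theorem of Chai (\cite[\S5]{Cha}, \cite[\S9]{CO}), the $\SL_2(F_\ell)$-orbit of an ordinary point is Zariski dense in it. So the left side is the supremum over the part of $\mathrm{Ig}$ above this component. So is the right side, by the $q$-expansion principle.

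(2) Let $Z$ be the closure of the $G(\A_f^p)$-orbit of $x_0$. Its smooth locus is Hecke stable and meets the orbit, so it contains $x_0$. The tangent space of the Shimura variety at $x_0$ is a sum of $r$-dimensional spaces indexed by $\fp\mid p$. By Chai's theorem, $Z$ contains the component through $x_0$ of the subvariety attached to $\U_{1,1}$. Hence the tangent space of $Z$ contains a line in each summand. It is also stable under the $p$-integral elements of $C(F)$, which are self-isogenies of $x_0$ and act irreducibly on each summand. So $Z$ contains the component through $x_0$, and by translation every component. As $\mathrm{Ig}$ is pro-\'etale over the ordinary locus, $\cG$ is dense in its special fibre.
\end{proof}

\section{Theta lifts}\label{s:theta}
Let $\omega$ be the Weil representation of $H(\A)\times G_{r,s}(\A)$ attached to $\delta$, to the standard additive character, and to the splitting characters $\mu^{r-s}$ on $H$ and $\mu^n$ on $G_{r,s}$ (see \cite{HKS}). We choose the signs in $\mu$ so that $H(F_\infty)$ fixes the Gaussian. Let $\cS_{r,s}$ be the finite part of $\omega$, and let $\theta_{r,s}(x,g;\phi)$ be the theta series of $\phi\in\cS_{r,s}$ tensored with the Gaussian. We abbreviate the index $(n,0)$ to $n$.

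For an orthogonal sum of Hermitian spaces, $\cS$ is the tensor product and $\theta$ restricts to the product. The form $\theta_{r,1}(x,\cdot\,;\phi)$ is holomorphic of scalar weight, with $k_r-k_{r+1}=n$.

At a split place we use the model of functions on $\Mat_{n,r+s}(F_v)$, in which
\[
\omega(h,g)\phi(u)=c(h,g)\,\phi(h^{-1}ug).
\]
Here $c$ is a product of powers of $\mu|\cdot|_v^{1/2}$ and $|\cdot|_v$, evaluated at $\det h$ and $\det g$. The \emph{standard vector} is the characteristic function of the integral matrices. At an inert place it is the lattice vector fixed by $H(\fo_v)\times G(\fo_v)$.

For $v\nmid p$, the $\cO$-valued functions in a Schr\"odinger model form a lattice stable under $H(F_v)\times G(F_v)$. Up to a scalar it does not depend on the model, because Fourier transforms only involve roots of unity and powers of $q_v^{1/2}$. We scale it so that the standard vector is primitive.

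At $p$, let $\widehat\phi_p$ be the Fourier transform of $\phi_p$ in the last $s$ columns. We only consider $\phi$ for which $\widehat\phi_p$ is supported on integral matrices, and we use the lattice where $\widehat\phi_p$ is $\cO$-valued. Together these lattices define a norm $\|\phi\|$, and $\phi$ is \emph{integral} if $\|\phi\|\le1$. The norm is invariant under $\cG$ and under $H(\A_f^p)\times H(\fo_p)$. The latter group maps onto $X$, and we take representatives of $X$ in it.

The isotropic line of $G_{1,1}$ identifies $\cS_{1,1}$ with the Bruhat--Schwartz functions on $V(\A_f)$. Let $\phi^\flat$ be the image of $\omega(\gamma_p)\phi$, scaled so that its supremum is $\|\phi\|$. Its component at $p$ is $\widehat\phi_p$, after rescaling the variables by units. Up to a constant factor,
\begin{equation}\label{e:qexp}
a_\beta(\theta_{1,1}(x,\cdot\,;\phi),\gamma_p)=\sum_{u\in V,\ (u,u)=\beta}\phi^\flat(x^{-1}u).
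\end{equation}

\begin{lemma}\label{l:norm}
One can scale $\theta_{1,0}$ and $\theta_{0,1}$, and hence all $\theta_{r,s}$, so that the following holds. For every prime $\ell\ne p$, every $x$ and every $\phi^\ell$ away from $\ell$,
\[
\max_{\|\phi_\ell\|\le1,\ z\in T(\fo_p)}|\theta_{r,s}(x,z;\phi^\ell\otimes\phi_\ell)|=\|\phi^\ell\|.
\]
In particular $\theta_{r,s}(x,g;\phi)\in\cO$ for integral $\phi$ and $g\in\cG$.
\end{lemma}
\begin{proof}
We may take $x=1$. Let first $(r,s)=(1,1)$. The space $V$ is dense in $V(\A_f^\ell)$, and $\phi_\ell$ can isolate any one term of \eqref{e:qexp}. So Lemma \ref{l:dense}(1) gives the identity up to a constant independent of $\ell$ and $\phi^\ell$. For a pure tensor in $\cS_{1,0}\otimes\cS_{0,1}$ both sides factor. This gives the identity, up to constants, for $(1,0)$ and $(0,1)$, and we scale these constants to $1$.

The identity says that a family of integral linear forms has no common kernel mod $\fP$. This property passes to tensor products.
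\end{proof}

\begin{lemma}\label{l:const}
For integral $\phi\in\cS_{n+1,1}$ we have $\|\theta_{n+1,1}(x,\cdot\,;\phi)\|\le1$. For $g\in\cG$, its boundary value at $\gamma_pg$ is $c(g)\,\theta_n(x,1;\phi^g)$. Here $c(g)\in\cO$ does not depend on $x$ or $\phi$, and $\phi^g\in\cS_n$ is obtained from $\omega(g)\phi\in\cS_n\otimes\cS_{1,1}$ by applying $\phi'\mapsto\phi'^\flat(0)$ to the second factor.
\end{lemma}
\begin{proof}
The first claim follows from Lemmas \ref{l:dense}(2) and \ref{l:norm}. Since $V$ is anisotropic, only $u=0$ contributes to the constant term in the mixed model. By (I1) this gives the formula, with $|c(g)|$ independent of $g$. Take $g=1$ and an integral $\phi$ for which $\theta_n(x,1;\phi^1)$ is a unit. The first claim then gives $|c(g)|\le1$.
\end{proof}

\section{Bruhat--Schwartz functions}\label{s:BS}
We fix $v_1,\tau,\sigma_0$ as in \S\ref{ss:H}, with $\mu$ unramified above $v_1$. We also fix
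\begin{enumerate}
\item a prime $\ell\ne p$, split completely in $E$ and not below $v_1$;
\item a finite set $S$ of split places prime to $p$, containing $v_1$, the places dividing $2\ell\delta\mathfrak d_F$, and the place where $\mu$ ramifies;
\item an integer $m\ge1$.
\end{enumerate}
Unless otherwise stated, forms on $H$ are invariant under $K(p^m)$ and under $H(\fo_v)$ for $v\notin S$, $v\nmid p$. We give volume $1$ to the product of these groups with $\prod_{v\in S}K(v)$. This product acts freely on $X$, and $K(v)$ has pro-order prime to $p$. So $\int_X$ is defined on such forms with values in any $\cO$-algebra.

\subsection{Tame families}
Fix a non-principal ultrafilter on the positive integers. ``Almost all $j$'' refers to it. Let $\Gamma$ be the ultrapower of $\Gal_E$. A sequence $w=(w_j)$ of places of $E$ has decomposition and inertia groups $\Gamma_w\supset I_w$ in $\Gamma$.

Let $E_0/F$ be a finite Galois extension. We always assume that it contains $E(\mu_p)$ and the field cut out by the mod $\fP$ Galois character of $\mu|\cdot|_E^{1/2}$.

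\begin{definition}
A \emph{tame family} for $E_0$ is a sequence $(Q_j,\psi_j)$ with the following properties.
\begin{enumerate}
\item $Q_j$ is a non-empty set of split places, of size independent of $j$. They lie outside $S$, are prime to $p$, and are unramified in $E_0$, with Frobenius conjugate to $\sigma_0$ in $\Gal(E_0/F)$.
\item $\psi_j\colon\Gal_E\to\Z/p^j$ is unramified outside $Q_j$, and trivial on $\A^\times$ under reciprocity.
\item The limit $\psi\colon\Gamma\to\Z_p$ is non-zero on $I_w$ for each sequence $w$ above $Q=(Q_j)$, and $\psi(\Frob_w)\ne0$ for each $w$ above $S$ or $p$.
\end{enumerate}
\end{definition}

At $v\in Q_j$ we have $q_v\equiv1\bmod p$, and the character $c(h,g)$ of \S\ref{s:theta} is trivial mod $\fP$.

Put $\cO_j=\cO[t]/\Phi_{p^j}(1+t)$ and $\Lambda_j=\cO_j/\fP=\kappa[t]/t^{p^j-p^{j-1}}$. Let $\Psi_j=(1+t)^{\psi_j}$ and $\Psi=(1+t)^\psi$. By class field theory and the determinant, $\Psi_j$ is also a character of $H(\A_f)$ trivial on $H(F)$.

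Let $B$ be a $\kappa$-vector space. A sequence $b_j\in B\otimes\Lambda_j$ is \emph{negligible} if, for each $N$, it is divisible by $t^N$ for almost all $j$. Sequences modulo negligible ones form a torsion-free module over $\Lambda=\kappa^*[[t]]$, where $\kappa^*$ is the ultrapower of $\kappa$. If $\dim B<\infty$, this module is $B\otimes\Lambda$.

\subsection{A choice of Bruhat--Schwartz function}
A \emph{test function} is an integral function $\phi=\phi_S\otimes\phi_p$ on $\Mat_n(F_S)\times\Mat_n(F_p)$, with $\phi_p$ supported on $\GL_n(\fo_p)$ and invariant under $K(p^m)$. We extend it to $\phi_j\in\cS_n\otimes\cO_j$ by
\[
\phi_{j,v}=\Psi_j\cdot\one_{\GL_n(\fo_v)}\quad(v\in Q_j),
\]
and by the standard vector elsewhere. Then $\Psi_j(x)\theta_n(x,y;\phi_j)$ is invariant under $H(\fo_v)$ for $v\in Q_j$.

Let $A$ be a finite-dimensional space of $\kappa$-valued forms, and $f=(f_j)\in A\otimes\Lambda$. Put
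\[
\Theta_j(f;\phi)(y)=\int_Xf_j(x)\Psi_j(x)\,\theta_n(x,y;\phi_j)\,dx\in\Lambda_j,\qquad y\in G_n(\A_f^p).
\]
We call $f$ \emph{null} if the sequence of functions $\Theta_j(f;\phi)$ is negligible for every test function $\phi$.

\begin{theorem}\label{t:twist}
Let $A_0$ be a finite-dimensional space of forms of type $\tau$, and let $E_0$ be given. There is a tame family for $E_0$ such that no non-zero element of $A_0\otimes\Lambda$ is null.
\end{theorem}

The proof is in \S\ref{s:heart}. The rest of this section prepares for it.

\begin{lemma}\label{l:GJ}
If $\Theta_j(f;\phi)$ is negligible whenever $\phi_S$ is supported on $\GL_n(F_S)$, then $f$ is null.
\end{lemma}
\begin{proof}
We remove the support condition at one $v\in S$ at a time. Fix the other components of $\phi$ and a sequence $y_j$. Let $\pi$ be the admissible $\kappa$-representation of $H(F_v)$ generated by $A$. The limit of $\Theta_j(\cdot\,;\cdot)(y_j)$ is an invariant $\Lambda[1/t]$-valued pairing between $\pi\otimes\Psi$ and the functions on $\Mat_n(F_v)$. It vanishes on functions supported on $\GL_n(F_v)$.

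If it is non-zero, it induces a non-zero pairing on the functions on the matrices of some rank $i<n$. Those functions are induced from the parabolic of type $(i,n-i)$. Its unipotent radical acts trivially on the inducing representation, and $z=\mathrm{diag}(1_i,\varpi1_{n-i})$ acts by a scalar in $\kappa^\times$. By Frobenius reciprocity, $z$ has an eigenvalue in $\Psi(z)^{-1}\kappa^\times$ on a Jacquet module of $\pi$. Jacquet modules are admissible \cite[II.3]{Vi1}, so all eigenvalues lie in $\kappa$. But $\Psi(z)\notin\kappa$, because $\psi(\Frob_w)\ne0$.
\end{proof}

\subsection{The lift to $G_{n+1,1}$}
Call a test function \emph{special} if $\phi_S$ is supported on $\GL_n(\fo_S)$. Let $\phi_j^+$ be the product of $\phi_j$ with the standard vector of $\cS_{1,1}$. By Lemma \ref{l:const} we can define
\[
\cF_j(f;\phi)=\int_Xf_j(x)\Psi_j(x)\,\theta_{n+1,1}(x,\cdot\,;\phi_j^+)\,dx\in\cV\otimes\Lambda_j.
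\]

\begin{lemma}\label{l:cusp}
If $f$ is null, the restriction of $\cF_j(f;\phi)$ to the boundary is negligible.
\end{lemma}
\begin{proof}
By Lemma \ref{l:const}, it suffices to show that $(\phi_j^+)^g$ is an $\cO_j$-combination of $G_n(\A_f^p)$-translates of functions $\phi'_j$, where $\phi'$ runs over a finite set of test functions independent of $j$ and $g\in\cG$. Left multiplication of $g$ by $P(\A_f^p)$ only translates $(\phi_j^+)^g$ and multiplies it by a unit. We argue place by place.

Outside $S\cup Q_j$ and $p$, the Iwasawa decomposition gives a translate of the standard vector. At $v\in S$ there are finitely many double cosets. At $p$ we get either $0$ or a right translate of $\phi_p$ by $\GL_n(\fo_p)$.

At $v\in Q_j$ we get an $\cO_j$-valued function which transforms by $\Psi_j$ under left translation by $\GL_n(\fo_v)$. A singular matrix is fixed by elements of any unit determinant, and $\Psi_j(k)-1$ is not a zero divisor for a suitable $k$. So the function is supported on $\GL_n(F_v)$. It is therefore a combination of right translates of $\phi_{j,v}$.
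\end{proof}

At a split place outside $S\cup Q_j$ and $p$, the spherical Hecke operators act on the standard vector according to the unramified theta correspondence \cite{Min}. The Hecke polynomial of $G_{n+1,1}$ is a twist of that of $H$, times a fixed quadratic factor. In particular the operators of $H$ can be expressed by those of $G_{n+1,1}$. In Galois terms, if $f$ has eigensystem $\fm$, then $\cF_j(f;\phi)$ has the eigensystem of
\begin{equation}\label{e:param}
\xi\otimes\bigl(1\oplus(M_\fm\otimes\Psi_j)\oplus\chi\bigr).
\end{equation}
Here $\xi$ is the Galois character of $\mu^n$ times a power of the norm. The representation $M_\fm$ is $\bar r_\fm$ or its dual, twisted by a fixed character of $\Gal(E_0/E)$ unramified above $v_1$. It satisfies $M_\fm^c\simeq M_\fm^\vee(1)$. Formula \eqref{e:param} fixes the sign in our identification of the two meanings of $\Psi_j$. From now on we twist the representations in (I3) by $\xi^{-1}$, so that $r_\Pi^c\simeq r_\Pi^\vee(1)$.

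For $v\in S\cup Q_j$, let $K'_v$ consist of the $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in\GL_{n+2}(\fo_v)$, with $d$ of size $2$, such that $a\equiv1$ and $c\equiv0$ modulo a large power of $\varpi$. It acts on $\phi_j^+$ by $\mu^n\circ\det$, which has order prime to $p$. The double cosets of $\mathrm{diag}(1_n,d)$ with $d^{-1}$ integral span a copy of the positive part of the spherical Hecke algebra of $\GL_2(F_v)$.

\begin{lemma}\label{l:eigen}
Let $\phi$ be special.
\begin{enumerate}
\item For $v\in S\cup Q_j$, $\cF_j(f;\phi)$ is an eigenvector of this algebra. The eigenvalues lie in $\kappa$, and are non-zero for central $d$.
\item $\cF_j(f;\phi)$ is an eigenvector of $U_{\fp,1}$, $U_{\fp,2}$ and the last two coordinates of $T(\fo_p)$, with eigenvalues in $\kappa^\times$.
\end{enumerate}
The eigenvalues do not depend on $f$ or $\phi$.
\end{lemma}
\begin{proof}
At each of these places $\phi_j^+(u,y)=\phi_0(u)\one(y)$, where $\phi_0$ is supported on $\GL_n(\fo_v)$ and $\one$ is the characteristic function of $\Mat_{n,2}(\fo_v)$. For $d^{-1}$ integral,
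\[
\sum_{b\in\Mat_{n,2}(\fo_v)/\Mat_{n,2}(\fo_v)d^{-1}}\phi_0(u)\,\one\bigl((ub+y)d\bigr)=\phi_0(u)\one(y),
\]
since one $b$ contributes if $y$ is integral, and none otherwise. This proves (1).

An element $t'\in T(F_p)$ acts on $\widehat\phi_p$ by a change of variables times a scalar $c'(t')$. We claim that $\bk(t')c'(t')$ is a unit. By weak approximation we may take $t'=z_p$ with $z\in T(F)$. Choose a function whose transform is supported on integral matrices both before and after the change of variables. The claim follows from \eqref{e:weight} and Lemma \ref{l:norm}, since $z_f^p$ preserves norms.

Write $y=(y_1,y_2)$. Up to units, $\bk(t_1)t_1$ and $\bk(t_2)t_2$ therefore send $\phi_j^+$ to $p^n\phi_j^+(u,y_1,y_2/p)$ and $p^n\phi_j^+(u,y/p)$. In the sum $[t_1]$, exactly $p$ terms contribute at each point of the support of $\phi_j^+$. In $[t_2]$ exactly one does. So both $U_{\fp,i}$ act by units. Finally, the last two coordinates of $T(\fo_p)$ fix $\phi_j^+$, so they act on $\mathrm{Ig}$ through the weight.
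\end{proof}

\section{Non-vanishing modulo $p$ of theta lifts}\label{s:main}
We deduce Theorem \ref{t:main} from Theorem \ref{t:twist}. At the places of $Q_j$ we need vectors of pro-$v$ level, so that they can be twisted by $\Psi_j$. We use Howe vectors (see \cite{Bar}).

Let $v\nmid p$ be split, and let $\mathbf e$ be a character of $F_v$ of conductor $\fo_v$. Put $J=dK(v)d^{-1}$ with $d=\mathrm{diag}(1,\varpi^2,\dots,\varpi^{2n-2})$. Let $e_J$ be the idempotent of the character $\mathbf e(\sum g_{i,i+1})$ of $J$. It has coefficients in $\cO$. Let $\phi_J$ be the characteristic function of the set of last rows of elements of $J$.

\begin{lemma}\label{l:howe}
Let $\pi,\pi'$ be irreducible generic unramified complex representations of $\GL_n(F_v)$, with spherical vectors $f,f'$ and Satake parameters $(a_i),(b_i)$. Let $\eta$ be an unramified character. For any invariant linear form $\mathcal B$ on $\pi\otimes\pi'\otimes\cS(F_v^n)\otimes\eta(\det)$, there is $e\in\Z$, depending only on $n$, with
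\[
[\GL_n(\fo_v):K(v)]\ \mathcal B(e_Jf,f',\phi_J)=q_v^e\prod_{i,i'}\bigl(1-\eta(\varpi)a_ib_{i'}\bigr)\,\mathcal B(f,f',\one_{\fo_v^n}).
\]
\end{lemma}
\begin{proof}
By multiplicity one \cite{Sun}, $\mathcal B$ is a multiple of the Rankin--Selberg integral divided by its $L$-factor \cite{JPSS}. On the normalized spherical data that integral is the $L$-factor. Let $N$ be the upper unipotent group and $W=e_JW^0$, where $W^0$ is the normalized spherical Whittaker function. The lower triangular part of $J$ fixes $W^0$, so $W(1)=1$.

Suppose that $W(g)\ne0$ with $g\in\GL_i$, $i<n$. Equivariance under column $i+1$ of $J\cap N$ gives $g_{i,i'}\equiv\delta_{i,i'}\bmod\varpi^{1+2(i-i')}$. So $g\in N\,\GL_{i-1}\,J$. By induction the restriction of $W$ to the mirabolic subgroup is supported on $NJ$. Hence the integrand for $(e_Jf,f',\phi_J)$ is the characteristic function of $N\backslash NJ$. Its volume is $[\GL_n(\fo_v):K(v)]^{-1}$ times a power of $q_v$.
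\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Write the Hermitian space of $G_{r,s}$ as the sum of the space of $G_n$, a coordinate line, and the remaining coordinates. Let $\theta_n,\theta',\theta''$ be the three kernels. We evaluate the last two at $g=1$. If $r+s=n+1$, then $\theta''=1$.

\emph{Step 1: a product of type $\tau$.} Choose a large prime $\ell_1\equiv1\bmod n$. By Chebotarev's theorem there is a split place $v_1$ whose Frobenius acts on $\bar r_f\oplus\chi$ as the element $\sigma$ of (C4), and such that $q_{v_1}$ has order $n$ modulo $\ell_1$. We take $\nu$ of order $\ell_1$. This defines $\tau$. We choose $\ell$ and $S$ as in \S\ref{s:BS}, with $f$ unramified outside $S$ and $p$.

By (C4), the unramified principal series with the Satake parameter of $\bar f$ at $v_1$ is irreducible \cite{Vi2}. It is then the only irreducible representation with its supercuspidal support. The Bernstein centre acts by a character on the representation generated by $\bar f$, and this character determines the supercuspidal support \cite{Hel}. So that representation contains the principal series. Let $I$ be an Iwahori subgroup. We obtain an $I$-fixed combination $\bar f_1$ of translates of $\bar f$ which generates a copy of $\kappa[H(\fo_{v_1})/I]$. Lift it to an $I$-fixed form $f_1$ over $\cO$.

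The restriction of $\tau\otimes\C$ to $\GL_{n-1}(k_{v_1})$ is the Gelfand--Graev representation, so it has a vector fixed by the Borel subgroup of $\GL_{n-1}(k_{v_1})$. That Borel subgroup is the stabilizer of a flag and a vector in general position. Hence there is an equivariant map
\[
\tau\to\cO[H(\fo_{v_1})/I]\otimes\cO[k_{v_1}^n]
\]
which is non-zero mod $\fP$. Let $\sum h_i\otimes\phi_i$ be an element of its image which is non-zero mod $\fP$, and view the $\phi_i$ as functions on $\fo_{v_1}^n$. For some $x$ we have $\sum f_1(xh_i)\phi_i\not\equiv0$. By Lemma \ref{l:norm} there are integral $\phi''$ and $\phi'$ (the latter away from $v_1$), standard outside $\ell$, such that
\[
b_0=\sum_i(h_i\tilde f)\cdot\theta'(\phi_i\otimes\phi'),\qquad\tilde f=f_1\theta''(\phi''),
\]
is non-zero mod $\fP$. The form $b_0$ is $\tau$-isotypic, and $\bar b_0$ has type $\tau$.

Choose a level $K_0$ as in \S\ref{s:BS} fixing all these data, with $K_{0,v_1}=K(v_1)$. Let $A_0$ be the space of forms of type $\tau$ and level $K_0$. Let $E_0$ contain the fields cut out by all eigensystems of level $K_0$. Take a tame family as in Theorem \ref{t:twist}.

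\emph{Step 2: twisting.} Fix $j$. Let $\int'$ be the integral for which $K(v)$, in place of $H(\fo_v)$, has volume $1$ at each $v\in Q_j$. Choose an $\cO$-valued $f'$ of level $K_0$ with $\int b_0f'\in\cO^\times$. We regard this integral as an invariant trilinear form in $\tilde f$, $f'$ and the components of $\phi'$ at $Q_j$, and decompose it over pairs $(\pi,\pi')$ of automorphic representations.

In a pair that contributes, $\pi_{v_1}$ has an Iwahori-fixed vector and $\pi'_{v_1}$ contains $\tau^\vee$. So $\pi'_{v_1}$ is supercuspidal. Its restriction to the mirabolic subgroup is compactly induced from a generic character, and this forces $\pi_{v_1}$ to be generic. Thus $\pi$ and $\pi'$ are generic at $Q_j$, and Lemma \ref{l:howe} applies. The element $\sigma_0$ is unipotent on $\bar r_\pi$ and has no eigenvalue $1$ on $\bar r_{\pi'}$. So the Euler factors in Lemma \ref{l:howe} are units.

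Their product is a Hecke operator on $\tilde f\otimes f'$ with coefficients in $\cO$. On the contributing pairs it has an inverse which is a polynomial in it over $\cO$. Apply this inverse to $\tilde f\otimes f'$, and then apply Lemma \ref{l:howe} at each $v\in Q_j$. We find Hecke translates $\tilde f_j$ of $\tilde f$ and $f'_j$ of $f'$ such that
\[
\int'b_jf'_j\in\cO^\times,\qquad b_j=\sum_i(h_ie_J\tilde f_j)\cdot\theta'(\phi_i\otimes\phi'_J).
\]
Here $e_J$ is the product of the idempotents at $Q_j$, and $\phi'_J$ is $\phi'$ with its components at $Q_j$ replaced by $\phi_J$. Put
\[
g_j=\int'_{H(\fo_{Q_j})}k\cdot(\bar b_j\Psi_j^{-1})\,dk\in A_0\otimes\Lambda_j.
\]
Modulo $t$ we have $\int g_jf'_j=\int'b_jf'_j\ne0$. So $g=(g_j)$ is a non-zero element of $A_0\otimes\Lambda$.

\emph{Step 3: conclusion.} By Theorem \ref{t:twist}, $g$ is not null. So for some $j$, some test function $\phi$ and some $y$,
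\[
0\ne\Theta_j(g;\phi)(y)=\int'\bar b_j(x)\,\theta_n(x,y;\phi_j)\,dx .
\]
Expand $\phi_j$ in powers of $t$, and $\phi_p$ in right translates of $\one_{K(p^m)}$. Expand $\bar b_j$ as a combination of products $(h\bar f)\theta'\theta''$, with $h\in H(F_{v_1})\times H(F_{Q_j})$ and with integral functions standard at $p$ and at the inert places. One term is non-zero. Change variables by $h$, and move the translation at $p$ into the point $y$.

The integrand is now $f\cdot\theta_{r,s}$, at a point of $\cG$, for a function of the shape stated in the theorem. Both $f$ and this function are fixed by a group $K$ which is $K(p^m)$ at $p$, pro-$v$ at $v\in S\cup Q_j$, and $H(\fo_v)$ elsewhere. The integral is a unit times the sum \eqref{e:lift}.
\end{proof}

\section{Non-vanishing modulo $p$ of twisted lifts}\label{s:heart}
\subsection{Preliminaries}\label{ss:prelim}
Fix a tame family and a large finite field $\F\subset\kappa$, and put $L=\F((t))$. A \emph{limit representation} is a finite-dimensional $L$-representation of $\Gamma$ with a stable lattice whose reduction modulo each $t^N$ is an ultraproduct of representations unramified outside $S\cup Q_j$ and $p$. We define its global and local cohomology by taking the ultraproduct modulo $t^N$, then the inverse limit over $N$, and then inverting $t$. For fixed $N$ the groups have bounded order, as $\#Q_j$ is fixed. So long exact sequences and Poitou--Tate duality pass to the limit. The group $H^1$ classifies extensions of limit representations.

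Let $M$ be one of the representations $M_\fm$ of type $\tau$, factoring through $\Gal(E_0/E)$, and put $M_L=M\otimes_\F L(\Psi)$. Then $M_L^c\simeq M_L^\vee(1)$. For $w$ above $S$, $Q$ or $p$, some Frobenius lift $\varphi\in\Gamma_w$ has $\Psi(\varphi)\ne1$. Its eigenvalues on $M_L$ are transcendental over $\F$. So the local $H^0$ and $H^2$ of $M_L$ vanish at these places. For $w\nmid p$ the local $H^1$ vanishes too, by the Euler characteristic formula.

Let $\lambda\colon\Gal_E\to\F_p$ cut out the first layer of the cyclotomic $\Z_p$-extension. Let $R$ be $L$ or $L[\varepsilon]$, where $\varepsilon^2=0$, and put $M_{L[\varepsilon]}=M_L\otimes(1+\varepsilon\lambda)$. Define
\begin{align*}
\Sel(M_R)&=\{x\in H^1(M_R): x_w=0\text{ for }w\in\Sigma^c\},\\
\Sel'(M_R)&=\{y\in H^1(M_R^\vee(1)): y_w=0\text{ for }w\in\Sigma\}.
\end{align*}
These are dual Selmer groups. Conjugation, combined with $\varepsilon\mapsto-\varepsilon$, identifies them.

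Let $x\in\Sel(M_R)$ and $y\in\Sel'(M_R)$. The cup product $y\cup x$ is locally trivial, so it is zero, because $p$ does not divide the class number. Hence there is a \emph{mixed extension} $\cE$, on which $\Gamma$ acts by matrices
\[
\begin{pmatrix}\chi&y&z\\0&M_R&x\\0&0&1\end{pmatrix}.
\]
At each $w$ above $S$, $Q$ or $p$, one of $x,y$ has a unique splitting. We use that of $y$ for $w\in\Sigma$, and that of $x$ otherwise. Removing $M_R$ by this splitting leaves a class $z_w\in H^1(E_w,R(1))=E_w^\times\otimes R$. For a character $\eta$ with values in $\F_p$, unramified outside these places, put
\[
\langle x,y\rangle_\eta=\sum_w\eta_w(z_w)\in R.
\]
By reciprocity this does not depend on the choice of $z$. It is a height pairing, and it has the usual description as a Bockstein map (cf.\ \cite[Ch.~11]{Nek}):
\begin{equation}\label{e:bock}
x\text{ lifts to a Selmer class of }M_R\otimes(1+u\eta)\bmod u^2\iff\langle x,y\rangle_\eta=0\text{ for all }y.
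\end{equation}
Indeed, the obstruction is $\eta\cup x$, in the $H^2$ of the Selmer complex, which is dual to $\Sel'(M_R)$. Its pairing with $y$ is $\eta\cup x\cup y\in H^3_c(R(1))$. Up to sign, $x\cup y\in H_c^2(R(1))$ is the image of $(z_w)$ under the boundary map. This gives \eqref{e:bock}.

The following theorem is proved in Appendix \ref{app}.

\begin{theorem}\label{t:sel}
Given $E_0$ and finitely many $M$ as above, there is a tame family for $E_0$ such that each $M$ satisfies
\begin{equation}\tag{Sel}
\dim_L\Sel(M_L)\le1,\quad\text{and}\quad\langle x,y\rangle_\lambda\ne0\ \text{ for all non-zero }x\in\Sel(M_L),\ y\in\Sel'(M_L).
\end{equation}
\end{theorem}

\subsection{Congruences with cusp forms}
\begin{proposition}\label{p:ribet}
Let $A$ be a finite-dimensional Hecke-stable space of forms of type $\tau$. Suppose that $M_\fm$ satisfies \textup{(Sel)} for every eigensystem $\fm$ in $A$. If $f\in A\otimes\Lambda$ is null, then $\cF_j(f;\phi)$ is negligible for every special $\phi$.
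\end{proposition}
\begin{proof}
Suppose that it is not.

\emph{Step 1: an eigenform.} Let $\mathfrak h\subset\mathrm{End}(A)$ be the finite Hecke algebra at the split places outside $S$ and $p$. Modulo negligible sequences, $\cF_j(f;\phi)$ generates a finite-dimensional $\Lambda[1/t]$-space under $\mathfrak h$ and $\GL_n(\fo_p)$. The upper unipotent subgroup of $\GL_n(\fo_p)$ acts through a finite $p$-group. So there is a non-zero vector fixed by it and killed by a maximal ideal $\fm$ of $\mathfrak h$. Put $M=M_\fm$.

We represent this vector by $\cF_j\in\cV\otimes\Lambda_j$, not divisible by $t$. By Lemmas \ref{l:cusp} and \ref{l:eigen} there are $N_j$, tending to infinity along the ultrafilter, with the following property. Modulo $t^{N_j}$, the form $\cF_j$ is cuspidal and $N_C$-invariant, it has the eigensystem \eqref{e:param}, and it is an eigenvector of the operators in Lemma \ref{l:eigen}. One $N_j$ serves for all places, because $\fm$ has a finite basis.

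Apply (I2) to the coefficients of $\cF_j$. Let $\TT_j$ be the algebra generated by all these operators on the resulting space of classical cusp forms, over a fixed $p$-adic integer ring with residue field $\F$. The eigenvalues give a homomorphism $\TT_j\to\F[t]/t^{N_j}$, and we localize $\TT_j$ at its maximal ideal.

The operators fail to be semisimple only at $S\cup Q_j$ and $p$. There they act through Jacquet modules, of length at most $(n+2)!$. So the nilradical of $\TT_j$ has bounded exponent. After dividing $N_j$ by this bound, we may assume that $\TT_j$ is reduced.

\emph{Step 2: a generalized matrix algebra.} Let $\mathcal R_j$ be the image of $\TT_j[\Gal_E]$ in $\prod\mathrm{End}(r_\Pi)$, over the points $\Pi$ of $\TT_j$. Its trace takes values in $\TT_j$. The residual constituents $1,M,\chi$ are absolutely irreducible and distinct, and we number them $1,2,3$. By \cite[Theorem 1.4.4]{BC}, $\mathcal R_j$ is a generalized matrix algebra, with entries finite $\TT_j$-modules $A_{ab}$.

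We claim that $A_{31}$ is faithful. Otherwise $1$ and $\chi$ lie in different irreducible constituents of some $r_\Pi$, so that $r_\Pi$ contains a character $\rho$ lifting $1$ or $\chi$. It is crystalline and pure of weight $-1$. So $\rho\rho^c=\chi$ on inertia at $p$. But $\bar\rho\bar\rho^c$ is $1$ or $\chi^2$, which is a contradiction.

Hence the Fitting ideal of $A_{31}$ is zero, and $A_{31}\otimes\F[t]/t^{N_j}$ has length at least $N_j$. Over $\F[t]/t^{N_j}$ the trace is that of $1\oplus(M\otimes\Psi_j)\oplus\chi$. So the products $A_{ab}A_{ba}$, $a\ne b$, vanish there \cite[Proposition 1.5.1]{BC}. In particular the radical of $\mathcal R_j\otimes\F$ has cube zero. Modulo its square, the radical is bounded by the Ext groups between $1,M,\chi$, and these are bounded independently of $j$. So the $A_{ab}$ have boundedly many generators.

Take the ultraproduct of the $\mathcal R_j\otimes\F[t]/t^N$, then the inverse limit over $N$, and invert $t$. We get a finite-dimensional generalized matrix algebra $\mathcal R=(B_{ab})$ over $L$, which is a quotient of $L[\Gamma]$. Its simple modules are $1,M_L,\chi$, its modules are limit representations, and
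\[
B_{ab}B_{ba}=0\ \ (a\ne b),\qquad B_{31}\ne0.
\]

\emph{Step 3: local conditions.} Let $\cL$ be an $\mathcal R$-module in which each simple module occurs at most once. Let $w$ lie above $S$, $Q$ or $p$, and choose $\varphi\in\Gamma_w$ as in \S\ref{ss:prelim}. Write $\cL=\cL^0\oplus\cL^1$, where the eigenvalues of $\varphi$ are algebraic over $\F$ on $\cL^0$ and transcendental on $\cL^1$. We claim:
\begin{enumerate}[label=(\roman*)]
\item If $w\nmid p$, then $I_w$ acts trivially on $\cL^0$.
\item If $w\in\Sigma$, then $\cL^1$ is $\Gamma_w$-stable. If $w\in\Sigma^c$, then $\cL^0$ is $\Gamma_w$-stable.
\item If $w\mid p$ and $1$ occurs in $\cL$, then $\cL/\cL^1$ (for $w\in\Sigma$) or $\cL^0$ (for $w\in\Sigma^c$) has a non-zero $\Gamma_w$-fixed vector.
\end{enumerate}

Let $w\nmid p$ lie above $v$. The operators of Lemma \ref{l:eigen}(1) define a quadratic polynomial $P_2\in\TT_j[Y]$. Since the central operator is invertible, the Jacquet module of type $(n,2)$ of each $\Pi_v$ has, after our twist, a $\GL_2$-spherical constituent with Hecke polynomial $P_2$. So the characteristic polynomial of $\varphi$ factors as $P_nP_2$ over $\TT_j$. Let $D\in\TT_j$ be the resultant of $P_n(Y)$ and $P_2(Y)P_2(q_vY)P_2(Y/q_v)$.

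If $D(\Pi)\ne0$, the two parts of the supercuspidal support of $\Pi_v$ are disjoint and unlinked. Then $\Pi_v$ is irreducibly induced, with a spherical $\GL_2$-factor, and the $P_2$-part of $r_\Pi$ is an unramified direct summand. Therefore
\[
D\,(\iota-1)P_n(\varphi)=0\quad\text{in }\mathcal R_j,\text{ for all }\iota\text{ in inertia}.
\]
In the limit $P_2$ has constant coefficients, by Lemma \ref{l:eigen}. So $P_n$ becomes the characteristic polynomial of $\varphi$ on $M_L$. Then $D\ne0$ and $P_n(\varphi)\cL=\cL^0$. This proves (i).

Let $w\mid p$. By (I3) we have characters $\xi_1,\xi_2$ with values in $\TT_j^\times$, and the characteristic polynomial $P_n\in\TT_j[Y]$ of $\varphi$ on the $n$-dimensional piece. For $\sigma,\sigma'\in\Gal_{E_w}$ put $\Delta=(\sigma-\xi_1(\sigma))(\sigma'-\xi_2(\sigma'))$. In $\mathcal R_j$ we have
\[
P_n(\varphi)\Delta=0\quad(w\in\Sigma),\qquad\Delta P_n(\varphi)=0\quad(w\in\Sigma^c).
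\]
In the limit the $\xi_i$ have constant values, by Lemma \ref{l:eigen}. Comparing eigenvalues of all Frobenius lifts gives $\{\xi_1,\xi_2\}=\{1,\chi\}$. The weight of the theta kernel has $k_{n+1}-k_{n+2}=n$, so the same holds modulo $p-1$ for every $\Pi$. By \eqref{e:ratio}, $\xi_1/\xi_2=\chi^{-1}$ on inertia in the limit. As $p>3$, this forces $\xi_1=1$ and $\xi_2=\chi$.

The elements $\Delta$ span the product $\mathfrak a_1\mathfrak a_\chi$ of the kernels of $1$ and $\chi$ in $L[\Gamma_w]$. This is a two-sided ideal containing $(\varphi-1)(\varphi-\chi(\varphi))$. So for $w\in\Sigma$ we have $\cL^1=\mathfrak a_1\mathfrak a_\chi\cL$, and for $w\in\Sigma^c$ the space $\cL^0$ is the kernel of $\mathfrak a_1\mathfrak a_\chi$. This proves (ii). The module in (iii) is killed by $\mathfrak a_1\mathfrak a_\chi$ but not by $\mathfrak a_\chi$, which proves (iii).

\emph{Step 4: the contradiction.} Let $\mathcal P=L\oplus(M_L\otimes B_{21})\oplus B_{31}$ be the projective cover of the trivial $\mathcal R$-module.

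Suppose that $B_{31}\ne B_{32}B_{21}$. Then $\mathcal P$ has a quotient which is a non-split extension of $1$ by $\chi$. By (i) and (iii) it is unramified outside $p$ and split at $p$. A coefficient of its class is a non-zero element of $H^1(E,\F(1))$ with the same local properties. By Kummer theory this contradicts (C3).

So $B_{31}=B_{32}B_{21}$, and $B_{21}\ne0$. Also $B_{23}B_{31}=0$, so $B_{31}$ is a submodule of $\mathcal P$. Each non-zero linear form on $B_{21}$ gives a quotient of $\mathcal P/B_{31}$ which is a non-split extension of $1$ by $M_L$. By (ii) its class lies in $\Sel(M_L)$. By (Sel), $B_{21}$ is a line.

Now divide $\mathcal P$ by a hyperplane of $B_{31}$. The result is a mixed extension with $x\ne0$, and $y\ne0$ since $B_{31}=B_{32}B_{21}$. By (ii), $x\in\Sel(M_L)$ and $y\in\Sel'(M_L)$. By (iii), $z_w=0$ for $w\mid p$. By (i), $z_w$ is a unit for $w\nmid p$, and $\lambda$ is unramified there. So $\langle x,y\rangle_\lambda=0$, contrary to (Sel).
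\end{proof}

\subsection{Proof of Theorem \ref{t:twist}}
Put $K^\ell=\prod_{v\nmid\ell}H(\fo_v)$. For $x\in H(\A_f)$, let $V_x\subset V$ be the $\fo_E[1/\ell]$-lattice defined by $x$ away from $\ell$. For $\beta\in F$ and a compact open set $Y\subset V(F_\ell)$, put
\[
R_{\beta,Y}(x)=\#\{u\in V_x:(u,u)=\beta,\ x_\ell^{-1}u\in Y\}\bmod p .
\]
We call these functions on $X/K^\ell$ \emph{representation numbers}. Multiplication by them preserves the type $\tau$.

\begin{corollary}\label{c:mult}
In Proposition \ref{p:ribet}, the product $f\cdot R_{\beta,Y}$ is null.
\end{corollary}
\begin{proof}
The values of $\cF_j(f;\phi)$ on $\cG$ are uniformly negligible for special $\phi$. At $v\in S$, the $G_{n+1,1}(F_v)$-translates of the functions $\phi^+$ include, up to units, the characteristic functions of the sets
\[
\{(u,y):u\in K(v^a)u_0,\ y\in ub+\varpi^a\Mat_{n,2}(\fo_v)\},\qquad u_0\in\GL_n(F_v),\ b\in\Mat_{n,2}(F_v).
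\]
These span all integral functions supported where $u$ is invertible.

Let $\phi$ be a test function with $\phi_S$ supported on $\GL_n(F_S)$. Let $\phi'\in\cS_{1,1}$ be the integral function, standard outside $S$, for which \eqref{e:qexp} is $R_{\beta,Y}$. We conclude that
\[
\int_Xf_j(x)\Psi_j(x)\,\theta_n(x,y;\phi_j)\,\theta_{1,1}(x,g;\phi')\,dx
\]
is negligible, uniformly in $y$ and in the CM points $g$ of $G_{1,1}$. Apply Lemma \ref{l:dense}(1) to each coefficient in $t$. By the normalization in Lemma \ref{l:norm}, $\Theta_j(fR_{\beta,Y};\phi)$ is negligible. Now use Lemma \ref{l:GJ}.
\end{proof}

\begin{lemma}\label{l:sep}
The representation numbers generate the $\F_p$-algebra of locally constant functions on $X/K^\ell$.
\end{lemma}
\begin{proof}
The set $X/K^\ell$ is profinite, so it suffices to separate points. The vectors of length $\beta$ in $x_\ell^{-1}V_x$ form a closed discrete subset of $V(F_\ell)$. Taking $Y$ small, we see that the values $R_{\beta,Y}(x)$ determine $x_\ell^{-1}V_x$. If $x$ and $x'$ have the same values, then $\gamma=x'_\ell x_\ell^{-1}$ maps $V_x$ onto $V_{x'}$. So $\gamma\in H(F)$ and $\gamma x\in x'K^\ell$.
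\end{proof}

\begin{proof}[Proof of Theorem \ref{t:twist}]
For a test function $\phi$, let $\phi^\circ$ be its extension by standard vectors at all places outside $S$ and $p$. We first show that for every non-zero $f\in A_0$ there are a compact open $K^\ell$-stable set $\Omega\subset X$ and a test function $\phi$ with
\begin{equation}\label{e:local}
\int_Xf(x)\one_\Omega(x)\,\theta_n(x,1;\phi^\circ)\,dx\ne0 .
\end{equation}
Choose $x$ with $f(x)\ne0$. Let $K_0^\ell\subset K^\ell$ fix $A_0$, with components $K(p^m)$ at $p$, a deep principal congruence subgroup at the places of $S$ prime to $\ell$, and $H(\fo_v)$ elsewhere. Take $\phi_v=\one_{K_{0,v}}$ at $p$ and at those places of $S$. Then
\[
\phi^\sharp=\sum_{k\in K^\ell/K_0^\ell}f(xk)\,\omega(k)\phi^{\circ,\ell}
\]
is non-zero, as the terms have disjoint supports. By Lemma \ref{l:norm}, after translating $\phi_p$ by $T(\fo_p)$, there is an integral $\phi_\ell$ with $\theta_n(x,1;\phi^\sharp\otimes\phi_\ell)\ne0$ in $\kappa$. Take $\Omega=xK^\ell K'_\ell$ with $K'_\ell$ small. The integral \eqref{e:local} is then a unit times this value.

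Since $\dim A_0<\infty$, finitely many pairs $(\Omega_i,\phi_i)$ suffice for all $f$. By Lemma \ref{l:sep}, the $\one_{\Omega_i}$ are polynomials in finitely many representation numbers. Let $A\supset A_0$ be the space of forms of type $\tau$ of a level which fixes these representation numbers. Enlarge $E_0$ so that it contains the fields cut out by all eigensystems in $A$. Only now do we choose the tame family, by applying Theorem \ref{t:sel} to these eigensystems.

Let $f\in A_0\otimes\Lambda$ be null and non-zero. After dividing by a power of $t$, we may assume that $f_j^0=f_j\bmod t$ is non-zero for almost all $j$. By repeated use of Corollary \ref{c:mult} inside $A\otimes\Lambda$, each $f\one_{\Omega_i}$ is null. So for almost all $j$, we have $\Theta_j(f\one_{\Omega_i};\phi_i)\equiv0\bmod t$ for all $i$. Fix such a $j$.

For $v\in Q_j$, we have $\phi_{i,j,v}\equiv\one_{\GL_n(\fo_v)}\bmod t$. Tamagawa's identity reads
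\[
\one_{\GL_n(\fo_v)}=\Bigl(\sum_{a=0}^n(-1)^aq_v^{a(a-1)/2}T_{v,a}\Bigr)*\one_{\Mat_n(\fo_v)},
\]
where the $T_{v,a}$ are the usual Hecke operators. Let $Z_i$ be the space of $f'\in A$ such that $\int f'(x)\theta_n(x,y;\phi_i^\circ)\,dx=0$ for all $y$. The identity shows that $\mathcal T(f_j^0\one_{\Omega_i})\in Z_i$, for a Hecke operator $\mathcal T$ at $Q_j$. The eigenvalues of $\mathcal T$ on $A$ are products of factors $\det(1-\bar r_\fm(\sigma_0)^{\pm1})$. They are non-zero by Lemma \ref{l:type}, so $\mathcal T$ is invertible on $A$.

Left and right convolution agree on $\one_{\Mat_n(\fo_v)}$, and right convolution only translates $y$. So $\mathcal T$ preserves $Z_i$, and $f_j^0\one_{\Omega_i}\in Z_i$ for all $i$. This contradicts \eqref{e:local}.
\end{proof}

\appendix
\section{Selmer groups in tame families}\label{app}
We prove Theorem \ref{t:sel}. Recall that each $M$ is absolutely irreducible of dimension $n$ prime to $p$, and that $M^c\simeq M^\vee(1)$. The element $\sigma_0$ fixes $\mu_{p^\infty}$ and has no eigenvalue $1$ on $M$ or $M^c$. So if a place $v$ has Frobenius $\sigma_0$ in $E_0$, then $M$ has no local cohomology above $v$. The same holds for any successive extension of copies of $M$. In particular, allowing ramification at $v$ does not change a Selmer group.

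\subsection{Ring class characters}
Let $v=ww^c$ be split, with $q_v\equiv1\bmod p^j$. The class number of $E$ and the number of its roots of unity are prime to $p$. So there is a unique character $\eta\colon\Gal_E\to\Z/p^j\simeq\mu_{p^j}$, unramified outside $v$ and trivial on $\A^\times$, which is the power residue symbol on the units at $w$.

Let $w'$ be another place, $h$ the class number, and $w'^h=(a)$. By reciprocity, $h\,\eta(\Frob_{w'})$ is, up to sign, the value at $\Frob_w$ of the Kummer cocycle of $a/a^c$.

Let $w'$ lie above $S$ or $p$. Then $a/a^c$ is not a root of unity, so its Kummer cocycle on $\Gal_{E_0(\mu_{p^\infty})}$ has open image in $\Z_p$. Hence some $\sigma\in\sigma_0\Gal_{E_0(\mu_{p^\infty})}$ gives a non-zero value to each of these finitely many cocycles. By Chebotarev's theorem choose split places $v_j$ whose Frobenius agrees with $\sigma$ on $E_0(\mu_{p^j})$ and on the $p^j$-th roots of the $a/a^c$. The corresponding characters form a tame family. So tame families exist.

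\subsection{Adding a place}
Fix a tame family. Let $\Gamma_0\subset\Gamma$ consist of the sequences $(\alpha_j)$ such that $\alpha_j$ fixes $E_0(\mu_{p^\infty})$ and $\psi_j(\alpha_j)=0$. It is normal and stable under $c$. Classes $x\in\Sel(M_R)$ and $y\in\Sel'(M_R)$ restrict to homomorphisms on $\Gamma_0$. For $\alpha,\beta\in\Gamma_0$ put
\[
\Phi(\alpha,\beta)=y(\alpha)x(\beta)-y(\beta)x(\alpha),\qquad\Phi^c(\alpha,\beta)=\Phi(\alpha^c,\beta^c).
\]

\begin{lemma}\label{l:add}
Suppose that neither $\Phi+\Phi^c$ nor $\Phi-\Phi^c$ vanishes identically. Then there is a tame family for which $\dim_L\Sel(M_R)$ is smaller, while none of the other dimensions $\dim_L\Sel(M'_{R'})$, for $M'$ in our finite set, is larger.
\end{lemma}
\begin{proof}
Choose a mixed extension $\cE$ of $x$ and $y$. Its lattice is a limit of representations $\cE_j$ modulo $t^{N_j}$, with $N_j\to\infty$ along the ultrafilter. Let $\sigma=(\sigma_j)$ be $\sigma_0$ or $\sigma_0[\alpha,\beta]$, with $\alpha,\beta\in\Gamma_0$. Choose a new split place $v_j=w_jw_j^c$ with Frobenius $\sigma_j$ at $w_j$, in a finite Galois extension of $F$. We take this extension to contain $E_0(\mu_{p^j})$, the field cut out by $\cE_j$, and the $p$-th roots of the elements $a/a^c$ attached to the places above $S\cup Q_j$ and $p$. Let $\eta_j$ be the character attached to $v_j$, and $\eta=(\eta_j\bmod p)$.

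We compare $\langle x,y\rangle_\eta$ for the two choices of $\sigma$. The terms at the old places depend only on the action of $\sigma$ on an abelian extension of $E(\mu_p)$, so they agree. The commutator $[\alpha,\beta]$ acts on $\cE$ as the unipotent matrix whose only non-zero entry off the diagonal is $\Phi(\alpha,\beta)$, in the corner. The class $z_w$ is unramified, and $\eta_w(z_w)$ is its value at Frobenius. So the term at $w$ changes by $\Phi(\alpha,\beta)$. The term at $w^c$ changes by $\Phi^c(\alpha,\beta)$, up to a fixed sign. By hypothesis, some choice of $\sigma$ therefore has $\langle x,y\rangle_\eta\ne0$. We fix it.

Let $\Lambda_2=\F[[t,u]]$, with $\Gamma$ acting by $\Psi\cdot(1+u)^{\lim\eta_j}$. Let $\bar M$ be $M$ if $R=L$, and $M\otimes(1+\varepsilon\lambda)$ otherwise. For a finite $\Lambda_2$-module $B$, consider the cocycles with values in $\bar M\otimes B$, together with trivializations at $\Sigma^c$, modulo coboundaries. Their ultraproduct is a left exact functor of $B$ with finite values. So it is $\mathrm{Hom}(\mathcal X,B)$ for a finitely generated $\Lambda_2$-module $\mathcal X$.

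At $u=0$ we get $\mathrm{Hom}(\mathcal X,L)=\Sel(M_R)$. By \eqref{e:bock}, $x$ does not lift to $L[u]/u^2$. So $\mathcal X$ is not free at the prime $(u)$, and its rank is less than $\dim_L\Sel(M_R)$. For all large $e$, the fibre of $\mathcal X$ at the prime $(u-t^{p^e})$ has dimension equal to this rank. That fibre is dual to the Selmer group of the family
\[
(Q_j\cup\{v_j\},\ \psi_j+p^e\eta_j),
\]
which is tame for large $e$. For any other $M'_{R'}$, the rank of the corresponding module is at most the old dimension, and the same specialization applies.
\end{proof}

\subsection{Proof of Theorem \ref{t:sel}}
Choose a tame family which minimizes the sum of $\dim_L\Sel(M_L)+\dim_L\Sel(M_{L[\varepsilon]})$ over our finite set.

An inertia element above $Q$ is central in $\Gamma/\Gamma_0$. A suitable one acts on $M_L$ by a scalar $\ne\pm1$, and on $M_L^c$ by its inverse. So $M_L\not\simeq M_L^c$, and restriction to $\Gamma_0$ is injective on $H^1$ of both. They are absolutely irreducible. Hence, if $x_1,\dots,x_d\in H^1(M_L)$ are linearly independent,
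\begin{equation}\label{e:span}
\text{the vectors }(x_i(\alpha),x_i(\alpha^c))_i,\ \alpha\in\Gamma_0,\text{ span }(M_L\oplus M_L^c)^d\text{ over }L.
\end{equation}
Let $\{\,,\}$ be the perfect bilinear form on the space of $M_L$ which gives $M_L^c\simeq M_L^\vee(1)$.

Suppose that $x,x'\in\Sel(M_L)$ are independent. Take $y(\alpha)=\{x'(\alpha^c),\cdot\}$. Then $\Phi$ and $\Phi^c$ are non-zero bilinear forms in the vectors \eqref{e:span}. The first involves only the coordinates $x(\alpha),x'(\alpha^c)$, and the second only $x(\alpha^c),x'(\alpha)$. So $\Phi\pm\Phi^c\ne0$, and Lemma \ref{l:add} contradicts minimality. Thus $\Sel(M_L)$ and $\Sel'(M_L)$ have dimension at most $1$.

Suppose that they have dimension $1$ and that $\langle\,,\rangle_\lambda$ vanishes. By \eqref{e:bock}, a generator lifts to a class $x\in\Sel(M_R)$, where $R=L[\varepsilon]$. The extension $M_R$ of $M_L$ by itself is non-split, since its determinant involves $1+n\varepsilon\lambda\ne1$. So \eqref{e:span} and Nakayama's lemma show that the vectors $(x(\alpha),x(\alpha^c))$ span $M_R\oplus M_R^c$ over $L$.

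Write $*$ for the involution $\varepsilon\mapsto-\varepsilon$, and take $y(\alpha)=\{x(\alpha^c)^*,\cdot\}$. Extend $\Phi\pm\Phi^c$ to an $L$-bilinear form on $M_R\oplus M_R^c$. On the pair of vectors $(0,b)$, $(a,0)$ its value is
\[
\{b^*,a\}\mp\{a^*,b\}.
\]
Replacing $a$ by $\varepsilon a$ multiplies the first term by $\varepsilon$ and the second by $-\varepsilon$. If the form vanished, we would get $2\varepsilon\{b^*,a\}=0$ for all $a,b$, which is false. So Lemma \ref{l:add} again contradicts minimality. This proves (Sel). \qed

\end{document}
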